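# Gaussian eigenvectors of Erdős–Rényi graphs at the optimal sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgade, Huang and Yau proved that bulk eigenvectors of Erdős–Rényi graphs and random regular graphs are asymptotically Gaussian when the degree $d$ grows like a power of the number $N$ of vertices. We find the optimal range for Erdős–Rényi graphs. If $d\ge(1+\varepsilon)\log N$, all bulk eigenvectors are Gaussian and optimally delocalized. If $d\to\infty$ arbitrarily slowly, all but $o(N)$ eigenvectors are Gaussian. Both conditions are sharp. For random regular graphs we extend the theorem to $(\log N)^C\le d\le N/2$ and to the entire nontrivial spectrum.

## 1. Introduction

Let $d\le N/2$, $p=d/N$ and $\sigma^2=d(1-p)$. Let $A$ be the adjacency matrix of the Erdős–Rényi graph $G(N,p)$ or of a uniform simple $d$-regular graph. Put $H=A/\sigma$, with eigenvalues $\lambda_1\le\dots\le\lambda_N$.

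**Eigenvectors are always normalized by $\|v\|^2=N$.** When we speak of the law of the $k$-th eigenvector $v_k$, the orthogonal basis of each eigenspace is chosen uniformly at random; in particular, signs are random. We write $\mathbf 1=(1,\dots,1)^T$. Constants $c,C>0$ depend only on parameters declared fixed, and $N$ is large.

### Previous results

Bourgade, Huang and Yau [BHY, Theorem 1.1] proved that, for a polynomial $P$, a unit vector $q\perp\mathbf 1$ and distinct indices $k_a\in[\kappa N,(1-\kappa)N]$,
$$\big|\mathbb E P(\langle q,v_{k_1}\rangle^2,\dots,\langle q,v_{k_n}\rangle^2)-\mathbb E P(g_1^2,\dots,g_n^2)\big|\le CN^{-c},\tag{1}$$
where the $g_a$ are independent standard Gaussians. They assume $d\ge N^\delta$, and also $d\le N^{2/3-\delta}$ for regular graphs.

For polynomially growing degree, Marcinek and Yau [MY] treated several directions jointly, and He, Huang and C. Wang [HHW1] treated the extreme eigenvectors of $G(N,p)$. For regular graphs of fixed degree, convergence to Gaussian waves was proved at the edge by He, Huang and Yau [HHY], and in the bulk by He, Huang and X. Wang [HHW2], following Backhausz and Szegedy [BS]. To my knowledge, Gaussianity has not been proved for $G(N,p)$ with $d=N^{o(1)}$.

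In that regime the best results concern delocalization and eigenvalues. The bound $\|v\|_\infty\le N^{o(1)}$ holds for $d\gg\log N$ by He, Knowles and Marcozzi [HKM], and in the bulk for $d\ge(1+\varepsilon)\log N$ by Alt, Ducatez and Knowles [ADK2].

Henheik and Knowles [HK] proved the optimal bulk bound $\|v\|_\infty^2\le C\log N$, and its isotropic version, for $C(\log N)^2\le d\le N^{1-\delta}$. They remark that it is unclear whether optimal delocalization persists down to $d\gg\log N$. Bulk eigenvalue universality is known down to $d=(\log N)^{2+\delta}$ for $G(N,p)$ [HK], and down to $d\gg(\log N)^{24}$ for regular graphs of growing degree [BH].

### New results

For $X=(x_1,\dots,x_n)\in\mathbb R^{N\times n}$, let $\Delta(X)$ be the quadratic Wasserstein distance between the empirical law of the $N$ rows of $X$ and the standard Gaussian law on $\mathbb R^n$. Then
$$|\Delta(X)-\Delta(X')|\le N^{-1/2}\|X-X'\|_F ,$$
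and $\Delta\le2\sqrt n$ for a tuple of eigenvectors. If $Z$ has independent standard Gaussian entries, then $\mathbb E\Delta(Z)^2\le CN^{-c}$ [FG].

**Theorem 1 (every bulk eigenvector).** Fix $n\ge1$, $\kappa>0$ and $\varepsilon>\varepsilon'>0$. Consider $G(N,p)$ with $(1+\varepsilon)\log N\le d\le N/2$.

**(a)** With probability at least $1-CN^{-\varepsilon'}$, every eigenvector with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies
$$\|v\|_\infty^2\le C\log N,\qquad \frac1N\sum_i e^{c\,v(i)^2}\le Cd^2 .$$

**(b)** With probability at least $1-Cd^{-c}$, every $n$-tuple $V$ of orthogonal eigenvectors with eigenvalues in this interval satisfies $\Delta(V)\le Cd^{-c}$.

**(c)** Fix $s\ge2$ and assume $d\ge(s/2+\varepsilon)\log N$. For any distinct $k_1,\dots,k_n\in[\kappa N,(1-\kappa)N]$, the vectors $v_{k_a}$ can be coupled with independent standard Gaussian vectors $Z_a\in\mathbb R^N$ so that
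$$\max_a\ \sup_{q\perp\mathbf 1,\ \|q\|=1}\ \mathbb E\,|\langle q,v_{k_a}-Z_a\rangle|^s\le Cd^{-c}.\tag{2}$$

**Theorem 2 (any diverging degree).** Fix $n$. Consider $G(N,p)$ with $d\to\infty$ and $d\le N/2$. There is a sequence $\epsilon_N\to0$ with the following properties.

**(a)** With probability $1-o(1)$, every orthogonal eigenbasis contains at least $(1-\epsilon_N)N$ vectors, any $n$ of which satisfy $\Delta\le\epsilon_N$.

**(b)** There is a deterministic set of at least $(1-\epsilon_N)N$ indices such that, for any distinct $k_1,\dots,k_n$ in it, (2) holds with $s=2$ and right side $\epsilon_N$.

**Theorem 3 (regular graphs, whole spectrum).** Fix $n$ and $s\ge2$. There is $C_0$ such that the following holds for the random $d$-regular graph with $(\log N)^{C_0}\le d\le N/2$. The conclusion of Theorem 1(b) holds for all eigenvectors orthogonal to $\mathbf 1$, and (2) holds for all distinct $k_1,\dots,k_n\le N-1$. For $s=2$ one can take $C_0=61$.

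By Hölder's inequality, (2) gives convergence of all joint moments of order at most $s$, in any fixed number of directions. In particular, for $G(N,p)$, **(1) holds with error $Cd^{-c}$ as soon as $d\ge(\deg P+\varepsilon)\log N$.** Theorems 1 and 3 therefore contain [BHY, Theorem 1.1], including its polynomial rate. Theorem 1(a) answers the question from [HK] for the sup-norm.

### Sharpness

* If $d\le(1-\varepsilon)\log N$, there is an isolated vertex $i$ with high probability. Then $\sqrt N e_i$ is an eigenvector with eigenvalue $0$, so Theorem 1(a) and (b) fail.
* If $d$ is bounded, a positive fraction of the vertices is isolated, so Theorem 2(a) fails.
* If $(1+\varepsilon)\log N\le d\le B\log N$, then high moments diverge. Indeed, vertex 1 is isolated with probability at least $N^{-B}/2$. Given this, Theorem 1(a) for the remaining graph shows that the kernel has dimension $O(\log N)$ with high probability. Its indices are $N/2+o(N)$ by the semicircle law. For $q=(e_1-e_2)/\sqrt2$, some bulk index $k$ therefore has $\mathbb E\langle q,v_k\rangle^{2\ell}\ge cN^{\ell-B-1}(\log N)^{-\ell}$. So $d/\log N\to\infty$ is the right condition for convergence in (1) for all polynomials.

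We do not optimize the exponent $c$, and we do not expect the lower bound on $d$ in Theorem 3 to be sharp.

### Method

Section 2 shows that an eigenvector with little mass on entries larger than $d^{1/30}$ is Gaussian. Studying the empirical laws of all approximate eigenvectors at once is an idea of [BS]. We express the existence of a non-Gaussian one as a ground state problem, and compare it with the Gaussian orthogonal ensemble (GOE) in the manner of [Ch, DMS].

Section 3 proves a local law for typical vertices down to the scale $(\log d)/N$, for every $d$ larger than a constant. The notion of typical vertices is inspired by [ADK1]. Section 4 deduces tail bounds for eigenvectors. As in [ESY], these come from lower bounds on positive quadratic forms. Section 5 passes to arbitrary directions by exchangeability, which was used for a similar purpose in [BKY, BHY].

## 2. Flat eigenvectors are Gaussian

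Put
$$L=d^{1/30},\qquad \tau(v)=\frac1N\sum_i v(i)^2\,1_{\{|v(i)|>L\}} .$$

**Proposition 4.** Fix $n$ and $R$. In either graph model, let $\epsilon\in[1/L,1]$ be deterministic. With probability at least $1-Cd^{-2/15}$, every $n$-tuple $V$ of orthogonal eigenvectors, each with eigenvalue in $[-R,R]$ and $\tau\le\epsilon$, satisfies $\Delta(V)\le C\epsilon^c$.

Write $\mathbf J=\mathbf 1\mathbf 1^T$ and $\Pi=\mathrm{Id}-\mathbf J/N$. We have $\mathbb EA=\rho(\mathbf J-\mathrm{Id})$, with $\rho=p$ for $G(N,p)$ and $\rho=d/(N-1)$ for regular graphs. Put $W=(A-\mathbb EA)/\sigma$.

Let $\Gamma_0$ be a GOE matrix with off-diagonal variance $1/N$, independent of $A$. Put $\Gamma=\Gamma_0$ for $G(N,p)$, and $\Gamma=\Pi\Gamma_0\Pi$ for regular graphs.

We use two known norm bounds, each valid with probability at least $1-1/N$.

* For regular graphs, $\|A-p\mathbf J\|\le C\sqrt d$ [CGJ, TY].
* For $G(N,p)$, delete all edges at any set of at most $10N/d$ vertices. If the resulting graph has maximal degree at most $2d$, its adjacency matrix $A'$ satisfies $\|A'-\mathbb EA\|\le C\sqrt d$ [LLV, Theorem 1.1].

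In $G(N,p)$, let $I_0$ consist of the vertices of degree greater than $2d$ and their neighbours. Chernoff's bound gives $\mathbb E|I_0|\le CNde^{-cd}$. For regular graphs put $I_0=\emptyset$. In both models, with probability at least $1-C/d$,
$$|I_0|\le N/d,\quad\text{and some matrix $W'$ with $\|W'\|\le C$ has the same rows as $W$ outside $I_0$.}\tag{3}$$

### 2.1 The Gaussian case

**Lemma 5.** Let $N^{-1/30}\le\epsilon\le\epsilon_0(n)$, where $\epsilon_0(n)$ is small. With probability at least $1-C/N$ the following holds. Suppose that $X=(x_1,\dots,x_n)$, a set $I\subset[N]$ and real numbers $\mu_a,\alpha_a$ satisfy, for all $a,b$,
$$|\langle x_a,x_b\rangle-N\delta_{ab}|\le\sqrt\epsilon N,\qquad|\langle x_a,\mathbf 1\rangle|\le\sqrt\epsilon N,\tag{4}$$
$$|I|\le\epsilon N,\qquad\sum_{i\in I}x_a(i)^2\le\epsilon N,\qquad\sum_{i\notin I}\big((\Gamma-\mu_a)x_a+\alpha_a\mathbf 1\big)(i)^2\le\epsilon N.\tag{5}$$
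Then $\Delta(X)\le C\epsilon^c$.

*Proof.* Put $h=\epsilon^{1/4}$. By standard GOE estimates, with probability at least $1-C/N$, we have $\|\Gamma_0\|\le3$ and every interval of length $2h$ contains at most $ChN$ eigenvalues of $\Gamma_0$.

Let $P$ be the orthogonal projection onto $\mathcal U_I=\{y:\ y|_I=0,\ y\perp\mathbf 1\}$. By (4) and (5), $\|x_a-Px_a\|\le C\sqrt{\epsilon N}$. Hence the vector
$$P(\Gamma_0-\mu_a)Px_a=P\big((\Gamma-\mu_a)x_a+\alpha_a\mathbf 1\big)-P\Gamma(x_a-Px_a)$$
has norm at most $C\sqrt{\epsilon N}$.

Let $(o_j)$ be an ordered orthonormal eigenbasis, with random signs, of the compression of $\Gamma_0$ to $\mathcal U_I$. Then $x_a$ is within $Ch\sqrt N$ of the span of those $o_j$ whose eigenvalues lie in $[\mu_a-h,\mu_a+h]$. By interlacing there are at most $ChN$ of these. By (4) and Gram–Schmidt, $X/\sqrt N$ is within Frobenius distance $Ch$ of an orthonormal $n$-frame
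$$U=(o_j)_{j\in J}\,B .$$
Here $J$ is a union of $n$ integer intervals with $|J|\le ChN$, and $B$ belongs to a fixed $h$-net of the orthonormal $n$-frames of $\mathbb R^J$. The net has size at most $(C/h)^{n|J|}$. Thus there are at most $\exp(CNh\log(1/h))$ triples $(I,J,B)$.

For a deterministic triple, $U$ is a uniform $n$-frame in $\mathcal U_I$, by orthogonal invariance. So it can be realized as the polar part of $PZ$, where $Z$ is a standard Gaussian $N\times n$ matrix. We have
$$\mathbb E\|Z-PZ\|_F^2\le n(\epsilon N+1),\qquad \|PZ/\sqrt N-U\|_F\le\|Z^TPZ/N-\mathrm{Id}\|_F ,$$
and the last quantity has mean $O(\epsilon+N^{-1/2})$. Therefore $\mathbb E\Delta(\sqrt NU)\le C\epsilon^c$.

The function $U\mapsto\Delta(\sqrt NU)$ is 1-Lipschitz. By concentration on the special orthogonal group, it exceeds its mean by $h^{1/3}$ with probability at most $\exp(-cNh^{2/3})$. For small $h$, a union bound over the triples finishes the proof. ∎

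### 2.2 Comparison

**Lemma 6.** Let $f$ be a smooth function of a symmetric matrix. Suppose all its partial derivatives of orders 1, 2 and 3 in the upper-triangular entries are bounded by $B$. Then
$$|\mathbb Ef(W)-\mathbb Ef(\Gamma)|\le CBN/\sqrt d .$$

*Proof for $G(N,p)$.* Replace the entries one at a time. Off the diagonal, the first two moments agree and the third absolute moments are $O(1/(N\sqrt d))$. By Taylor's formula these entries cost $O(BN/\sqrt d)$ in total. The diagonal entries cost $O(B\sqrt N)$. ∎

*Proof for regular graphs.* We use integration by parts through switchings, as in [BHKY, He]. Put $\bar A=\mathbf J-\mathrm{Id}-A$, $\bar d=N-1-d$ and $\Theta_{ij}=e_ie_j^T+e_je_i^T$. Fix $i\ne j$ and define
$$\xi^{kl}=\Theta_{ij}+\Theta_{kl}-\Theta_{ik}-\Theta_{jl},\qquad\chi^{kl}=\bar A_{ij}A_{ik}\bar A_{kl}A_{lj}.$$
The switching $A\mapsto A+\xi^{kl}$ is a bijection from the regular graphs with $\chi^{kl}=1$ to those with $A_{ij}\bar A_{ik}A_{kl}\bar A_{lj}=1$. So for every function $g$,
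$$\mathbb E\big[A_{ij}(\bar AA\bar A)_{ij}\,g(A)\big]=\sum_{k,l}\mathbb E\big[\chi^{kl}g(A+\xi^{kl})\big].$$

With $S=A-p\mathbf J$ we have
$$\bar AA\bar A=\tfrac{d\bar d^2}{N}\mathbf J+S(S+\mathrm{Id})^2,\qquad A\bar AA=\tfrac{d^2\bar d}{N}\mathbf J-S^2(S+\mathrm{Id}).$$
For $1\le r\le3$, the entries of $S^r$ are at most $d^2$ in absolute value, and $\|S^r\|_F^2\le CNd^3$ with probability at least $1-1/N$. By vertex symmetry, $\mathbb E|(S^r)_{ij}|\le Cd$. Subtracting $\sum_{k,l}\mathbb E[\chi^{kl}g(A)]=\mathbb E[\bar A_{ij}(A\bar AA)_{ij}g(A)]$ from the switching identity gives
$$\mathbb E[(A_{ij}-\rho)g]=\frac{N}{d\bar d(N-1)}\sum_{k,l}\mathbb E\big[\chi^{kl}\big(g(A+\xi^{kl})-g(A)\big)\big]+O\Big(\frac{\|g\|_\infty}N\Big).\tag{6}$$

Call $g$ *$B$-tame* if $|g|\le B$ on regular graphs and a switching changes $g$ by at most $B/\sqrt d$. Since $\sum_{k,l}\chi^{kl}\le d^2$, formula (6) gives
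$$\mathbb E[(A_{ij}-\rho)g]=O(\rho B/\sqrt d)\qquad\text{for $B$-tame }g.\tag{7}$$
It follows that, for $B$-tame functions $\phi_{kl}$,
$$\sum_{k,l}\mathbb E[\chi^{kl}\phi_{kl}]=\rho^2(1-\rho)^2\sum_{k,l}\mathbb E\phi_{kl}+O(Bd^{3/2}).\tag{8}$$
To see this, use (7) to replace $\bar A_{ij},A_{ik},A_{lj},\bar A_{kl}$ by $1-\rho,\rho,\rho,1-\rho$, in this order. Up to factors $1-\rho$, the functions multiplying them are
$$\sum_{k,l}A_{ik}\bar A_{kl}A_{lj}\phi_{kl},\qquad\sum_l\bar A_{kl}A_{lj}\phi_{kl},\qquad\rho\sum_k\bar A_{kl}\phi_{kl},\qquad\rho^2\phi_{kl}.$$
These are tame with constants $CBd^2$, $CBd$, $CBd$ and $B\rho^2$. The diagonal terms $k=i$, $l=j$ and $k=l$ cost $O(Bd)$. This proves (8).

Now let $g=g(W)$ and its partial derivatives of orders 1 and 2 be bounded by $B$. The increment in (6) is $\sigma^{-1}\partial_{\xi^{kl}}g+O(B/d)$, and the directional derivative $\partial_{\xi^{kl}}g$ is $CB$-tame. Also $N^{-2}\sum_{k,l}\xi^{kl}=\Pi\Theta_{ij}\Pi$. So (6) and (8) give
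$$\mathbb E[W_{ij}g(W)]=\frac1N\,\mathbb E\big[\partial_{\Pi\Theta_{ij}\Pi}\,g(W)\big]+O\Big(\frac B{N\sqrt d}\Big).$$
Gaussian integration by parts gives the same formula for $\Gamma$, with no error term.

Finally, differentiate $\mathbb Ef(\sqrt t\,W+\sqrt{1-t}\,\Gamma)$ in $t$ and apply these two formulas. The main terms cancel for each $i<j$. Including the diagonal entries, the derivative is
$$O\big(BN(td)^{-1/2}+B\sqrt N(1-t)^{-1/2}\big).$$
Integrate over $[0,1]$. ∎

### 2.3 Proof of Proposition 4

Since $\Delta(V)\le2\sqrt n$, we may assume that $\epsilon$ is smaller than any given constant. Then $L$ is large. Let $\psi(t)=L^2(1-e^{-t^2/L^2})$, so that
$$\tfrac12\min(t^2,L^2)\le\psi(t)\le\min(t^2,L^2),\qquad|\psi^{(r)}|\le CL^{2-r}\quad(r\le3).$$
A *configuration* is a triple $\omega=(X,\mu,\alpha)\in\mathbb R^{N\times n}\times\mathbb R^n\times\mathbb R^n$ with all entries in $L^{-1}\mathbb Z\cap[-L,L]$. Its energy at a symmetric matrix $Y$ is
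$$\mathcal H_\omega(Y)=\sum_{a,i}\psi\Big(\big((Y-\mu_a)x_a\big)(i)+\alpha_a\Big).$$

**Step 1: flat eigenvectors give low energy.** Assume (3), and let $V$ be as in the proposition. A column $v$ with eigenvalue $\lambda$ satisfies
$$(W-\mu')v+\alpha'\mathbf 1=0,\qquad\mu'=\lambda+\rho/\sigma,\qquad\alpha'=\rho\langle\mathbf 1,v\rangle/\sigma .$$
The rows outside $I_0$ show that $|\alpha'|\le C$. Hence $|\langle\mathbf 1,v\rangle|\le CN/\sqrt d$.

Set to zero the entries of $v$ exceeding $L$ in absolute value. Round the other entries, and $\mu',\alpha'$, towards zero onto $L^{-1}\mathbb Z$. Doing this for each column gives a configuration $\omega$ with $\|X-V\|_F^2\le2n\epsilon N$. By (3), the rows outside $I_0$ contribute at most $C\epsilon N$ to $\mathcal H_\omega(W)$. The remaining rows contribute at most $nL^2N/d$. So there is a constant $C_1\ge1$ such that
$$X\text{ satisfies (4) with }C_1\epsilon\text{ in place of }\epsilon,\qquad\mathcal H_\omega(W)\le C_1\epsilon N.\tag{9}$$

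**Step 2: for $\Gamma$, low energy forces Gaussianity.** Let $\mathcal S$ be the deterministic set of configurations that satisfy the first condition of (9) and have $\Delta(X)>C_2\epsilon^c$.

Suppose $\mathcal H_\omega(\Gamma)\le3C_1\epsilon N$. Let $I$ be the set of rows in which some argument of $\psi$ exceeds $L$ in absolute value. Then $|I|\le6C_1\epsilon N/L^2$. Since $|x_a(i)|\le L$, condition (5) holds with $6C_1\epsilon$ in place of $\epsilon$. By Lemma 5, for suitable $C_2$ and $c$,
$$\mathbb P\Big(\min_{\omega\in\mathcal S}\mathcal H_\omega(\Gamma)\le3C_1\epsilon N\Big)\le C/N .$$

**Step 3: transfer to $W$.** We may assume $\mathcal S\ne\emptyset$. Put
$$F=-L^{-2}\log\sum_{\omega\in\mathcal S}e^{-L^2\mathcal H_\omega}.$$
Since $\log|\mathcal S|\le CN\log L\le\epsilon L^2N$, we have $\min_{\mathcal S}\mathcal H_\omega-\epsilon N\le F\le\min_{\mathcal S}\mathcal H_\omega$.

A matrix entry appears in at most $2n$ terms of $\mathcal H_\omega$. So the partial derivatives of $\mathcal H_\omega$ of orders 1 to 3 are $O(L^2)$, and those of $F$ are $O(L^4\cdot L^6)$. Choose a smooth $\varphi$ with $1_{(-\infty,1]}\le\varphi\le1_{(-\infty,2]}$. Lemma 6 applies to $f=\varphi(F/(C_1\epsilon N))$ with $B=CL^{11}/N$. Therefore
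$$\mathbb P\Big(\min_{\mathcal S}\mathcal H_\omega(W)\le C_1\epsilon N\Big)\le\mathbb Ef(W)\le\frac CN+\frac{CL^{11}}{\sqrt d}\le Cd^{-2/15}.$$
Outside this event, no configuration from Step 1 lies in $\mathcal S$. Hence $\Delta(V)\le C_2\epsilon^c+\sqrt{2n\epsilon}$. ∎

## 3. A local law for all large degrees

Sections 3 and 4 concern $G(N,p)$.

### 3.1 A small ball estimate

**Lemma 7.** Let $Y$ be a deterministic real positive semidefinite $N\times N$ matrix with $\|Y\|\le N/M$. Let $0<b\le1$, and let $x\in\mathbb R^N$ have independent $\mathrm{Bin}(r,p)$ entries.

**(a)** If $Y_{jj}\ge b$ for at least half of the indices, then
$$\mathbb P\big(x^TYx\le br\sigma^2/128\big)\le3\exp\big(-b\min(r\sigma^2,M)/256\big).$$

**(b)** Let $r=1$ and $d\ge\log N$. For fixed $b,\gamma,D>0$ there are $\theta\in(0,\frac12)$ and $c,C>0$ with the following property. If $M\ge C\log N$ and $Y_{jj}\ge b$ for all but $\theta N$ indices, then
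$$\mathbb P\Big(x^TYx\le cd,\ \sum_jx_j\ge\gamma d\Big)\le CN^{-D}.$$

*Proof.* Let $g$ be a standard Gaussian vector. For $t>0$ put $y=\sqrt t\,Y^{1/2}g$, so that $e^{-tx^TYx/2}=\mathbb E_g e^{\mathrm i\langle y,x\rangle}$.

(a) Put $u=\min(r\sigma^2,M)$ and $t=u/(r\sigma^2)\le1$. Since $|1-p+pe^{\mathrm iy_j}|\le e^{-p(1-p)(1-\cos y_j)}$,
$$\mathbb Ee^{-tx^TYx/2}\le\mathbb Ee^{-r\sigma^2\Phi^2},\qquad\Phi=\Big(\frac2N\sum_j\sin^2(y_j/2)\Big)^{1/2}.$$
As a function of $g$, $\Phi$ is $\ell$-Lipschitz with $\ell^2=t/(2M)$. Also
$$\phi^2:=\mathbb E\Phi^2=\frac1N\sum_j(1-e^{-tY_{jj}/2})\ge tb/8 .$$
Gaussian concentration gives
$$\mathbb P(\Phi\le\phi/2)\le2e^{-\phi^2/(32\ell^2)}\le2e^{-bM/128}.$$
Here the first inequality is trivial if $\phi<4\ell$, and otherwise follows from $\mathbb E\Phi\ge\phi-\ell\ge3\phi/4$. Thus $\mathbb Ee^{-tx^TYx/2}\le3e^{-bu/128}$, and Markov's inequality proves (a).

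(b) If $d\ge C'\log N$ with $C'$ large, use (a). Otherwise $k=\sum_jx_j$ is at most $(\log N)^2$ except with probability $CN^{-D}$. Condition on a value $k\in[\gamma d,(\log N)^2]$.

The support of $x$ then consists of $k$ independent uniform indices, conditioned to be distinct. That conditioning event has probability at least $1/2$. Hence
$$\mathbb E\big[e^{-tx^TYx/2}\,\big|\,k\big]\le2\,\mathbb E|\Psi|^k,\qquad\Psi=\frac1N\sum_je^{\mathrm iy_j}.$$
Choose $\theta$ with $(4\theta)^\gamma\le e^{-D-1}$, and put $t=2b^{-1}\log(1/\theta)$. Then $0\le\mathbb E\Psi\le2\theta$, and $\Psi$ is $\sqrt{t/M}$-Lipschitz in $g$. So, if $M\ge C\log N$ with $C$ large,
$$\mathbb E|\Psi|^k\le(4\theta)^k+4e^{-M\theta^2/(2t)}\le5N^{-D-1}.$$
Apply Markov's inequality with $c\le2/(tC')$. ∎

### 3.2 The local law

For $z=E+\mathrm i\eta$ with $\eta>0$, put $M=N\eta$ and $G=(H-z)^{-1}$. Let $m=m(z)$ be the Stieltjes transform of the semicircle law, so $m=-1/(z+m)$ and $|m|\le1$. There is $b=b(\kappa)\in(0,1)$ such that, for $|E|\le2-\kappa$,
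$$|1-m^2|\ge2b,\qquad\text{and}\qquad\operatorname{Im}m\ge2b\ \text{ if }\eta\le1.$$
Define
$$\Lambda(z)=\frac1N\sum_i\min(|G_{ii}-m|,1).$$

**Proposition 8.** Fix $\kappa,\theta,D>0$. There is $C$ such that, whenever $C\le d\le N/2$, $|E|\le2-\kappa$ and $M\ge C\log d$,
$$\mathbb P(\Lambda(z)>2\theta)\le C(e^{-M}+N^{-D}).$$

For $T\subset[N]$, let $H^{(T)}$ be the minor with the vertices of $T$ removed. Let $G^{(T)}$ be its resolvent, padded with zeros to size $N$. A superscript $(T)$ on another quantity means that it is computed from $G^{(T)}$.

Removing one vertex changes the resolvent by a rank one matrix of norm at most $2/\eta$. Hence, for $T\subset T'$,
$$\frac1N\sum_i|G^{(T)}_{ii}-G^{(T')}_{ii}|\le\frac{2|T'\setminus T|}M.\tag{10}$$
Let $h_i$ be the $i$-th column of $H$. For $i\notin T$, the Schur complement formula gives
$$G^{(T)}_{ii}=-\frac1{z+h_i^TG^{(T\cup i)}h_i},\qquad|G^{(T)}_{ii}|\le\frac1{h_i^T(\operatorname{Im}G^{(T\cup i)})h_i}.\tag{11}$$
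We also use the Ward identity $\sum_k|G_{jk}|^2=\operatorname{Im}G_{jj}/\eta$.

We will apply Lemma 7 conditionally on a minor, with $Y=\operatorname{Im}G^{(T)}$. The rows of $Y$ in $T$ vanish, so the corresponding coordinates of $x$ may be filled with independent dummy variables. If $\eta\le1$, then $Y_{jj}\ge b$ for all but $N\Lambda^{(T)}/b$ indices.

*Proof of Proposition 8.* Put $K=128/b$. We may assume that $\theta$ is small in terms of $b$. For $\eta\ge1/\theta$ we have $\Lambda\le2\theta$ deterministically, so assume $\eta\le1/\theta$. The main point is to show that $\Lambda$ is very unlikely to lie in $[2\theta,3\theta]$.

**Step 1: stability.** Let $\mathrm{pr}$ be the nearest-point projection onto the closed disc with centre $m$ and radius $K+1$. Put
$$w=\frac1N\sum_i\mathrm{pr}(G_{ii}),\qquad y=-\frac1{z+w}.$$
Then $|w-m|\le(K+1)\Lambda$, and
$$y-m=my(w-m),\qquad w-y=(1-my)(w-m).$$
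If $\Lambda\le4\theta$, it follows that $|z+w|\ge3/4$, $|y-m|\le2|w-m|\le1$ and $|1-my|\ge b$.

Call $i$ *bad* if $|G_{ii}-y|>\delta$. Suppose $\Lambda\le4\theta$ and at most $\delta N$ vertices are bad. Since $\mathrm{pr}(y)=y$, we get $|w-y|\le(2K+3)\delta$. Hence $|y-m|\le C_b\delta$ and $\Lambda\le C_b\delta$. Fix $\delta<\theta/C_b$. We have shown:
$$\text{if }\Lambda\in[\theta,4\theta],\text{ then more than }\delta N\text{ vertices are bad.}\tag{12}$$

**Step 2: a given vertex is rarely bad.** Put
$$Q=h_1^TG^{(1)}h_1,\qquad\beta=\frac1N\#\{j:|G^{(1)}_{jj}|>K\}.$$
Let $d_j$ be the degree of $j$ after vertex 1 is removed, and let $\Xi$ be the event $\sum_{j\ne1}(d_j-d)^2\le10Nd$.

We have $\mathbb P(\Xi^c)\le CN^{-D-1}$. To see this, split each centred degree into the contributions of smaller and of larger neighbours. Each of the two resulting families is independent, with variances at most $d$ and $r$-th moments $O_r(d^{r/2})$. Now apply Rosenthal's inequality to the two sums of squares.

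We claim that, on $\Xi$,
$$\mathbb P\big(|Q-w^{(1)}|>\delta/8\ \big|\ H^{(1)}\big)\le C(d^{-1}+M^{-1}+d\beta).\tag{13}$$
We may assume $d\beta\le1$. Work on the coordinates $2,\dots,N$, and let $S$ be the set of those $j$ with $|G^{(1)}_{jj}|\le K$. Except with probability $d\beta$, the vector $h_1$ equals its restriction to $S$. Write this restriction as $\mu+\tilde h$, where $\mu=(p/\sigma)\mathbf 1_S$ and $\tilde h$ is centred.

On $\Xi$ we have
$$\mu=N^{-1}(H^{(1)}-z)\mathbf 1+\zeta,\qquad\zeta_j=\frac{d-d_j}{N\sigma}+\frac zN-\frac p\sigma1_{\{j\notin S\}},\qquad\|\zeta\|\le\frac C{\sqrt N}.$$
So $G^{(1)}\mu=\mathbf 1/N+G^{(1)}\zeta$ has norm at most $C\sqrt N/M$. With expectations conditional on $H^{(1)}$, this gives
$$|\mu^TG^{(1)}\mu|\le\frac p\sigma+|\zeta^TG^{(1)}\mu|\le\frac C{\sqrt d}+\frac CM,\qquad\mathbb E|\tilde h^TG^{(1)}\mu|^2\le\frac C{M^2}.$$
The term $\tilde h^TG^{(1)}\tilde h$ has mean $N^{-1}\sum_{j\in S}G^{(1)}_{jj}=w^{(1)}+O(\beta)$. By the Ward identity, its variance is at most
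$$\frac{K^2}{\sigma^2}+\frac2{N^2}\sum_{j\in S}\sum_k|G^{(1)}_{jk}|^2\le\frac{K^2}{\sigma^2}+\frac{2K}M .$$
Chebyshev's inequality proves (13).

By (10), $|w-w^{(1)}|\le2/M\le\delta/8$. So by (11), if $\Lambda\le4\theta$ and $|Q-w^{(1)}|\le\delta/8$, then vertex 1 is not bad.

**Step 3: a recursion for probabilities.** Let $I\subset[\theta,4\theta]$ be an interval, and let $I^t$ be its closed $t$-neighbourhood. On the event $\Lambda^{(12)}\le b/2$, Lemma 7(a) and (11) give
$$\mathbb P\big(|G^{(1)}_{22}|>K\ \big|\ H^{(12)}\big)\le3e^{-b\min(\sigma^2,M)/256}\le d^{-2}.$$
For $\eta>1$ the left side is zero. By vertex symmetry and (10),
$$\mathbb E\big[\beta\,1_{\{\Lambda^{(1)}\in I^{2/M}\}}\big]\le d^{-2}\,\mathbb P(\Lambda^{(12)}\in I^{4/M})\le d^{-2}\,\mathbb P(\Lambda\in I^{8/M}).$$
Combining this with (12), vertex symmetry and Step 2, we obtain
$$\begin{aligned}\delta\,\mathbb P(\Lambda\in I)&\le\mathbb P(\Lambda\in I,\ 1\text{ is bad})\\&\le\mathbb P\big(\Lambda^{(1)}\in I^{2/M},\ |Q-w^{(1)}|>\delta/8\big)\\&\le C(d^{-1}+M^{-1})\,\mathbb P(\Lambda\in I^{8/M})+CN^{-D-1}.\end{aligned}$$
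For $d$ and $M$ larger than a suitable constant, this gives
$$\mathbb P(\Lambda\in I)\le e^{-8/\theta}\,\mathbb P(\Lambda\in I^{8/M})+CN^{-D-1}.$$
Starting from $I=[2\theta,3\theta]$, we may apply this inequality $\lfloor\theta M/8\rfloor+1$ times. Hence
$$\mathbb P(\Lambda\in[2\theta,3\theta])\le e^{-M}+CN^{-D-1}.\tag{14}$$

**Step 4: continuity.** We have $|\eta\,\partial_\eta G_{ii}|\le\operatorname{Im}G_{ii}$, which is at most 2 when $|G_{ii}-m|\le1$. Also $|\eta\,\partial_\eta m|\le1$. So $\Lambda$ is 3-Lipschitz in $\log\eta$.

Put $\eta_j=\eta e^{j\theta/3}$. If $\Lambda(z)>2\theta$, take the last $j$ with $\Lambda(E+\mathrm i\eta_j)>2\theta$. Then $\eta_j<1/\theta$ and $\Lambda(E+\mathrm i\eta_j)\le3\theta$. Summing (14) over the $O(\log N)$ possible values of $j$ finishes the proof. ∎

## 4. Proof of Theorem 1(a)

Let $\mathcal D$ be the event that all degrees are at least $\gamma d$. By Chernoff's bound,
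$$\mathbb P(\mathcal D^c)\le2Ne^{-d(1-\gamma-\gamma\log(1/\gamma))}\le2N^{-\varepsilon'}$$
for a small constant $\gamma\in(0,1)$. Put $D=\varepsilon'+4$, and take $\theta$ from Lemma 7(b) with parameters $b,\gamma/2,D$.

Let $M=C_1\log N$ with $C_1$ large, and $\eta=M/N$. Choose a set $\mathcal Z$ of at most $N$ points $E+\mathrm i\eta$, with $|E|\le2-\kappa$, such that each $\lambda\in[-2+\kappa,2-\kappa]$ is within $2\eta$ of one of them. Call the eigenvectors with such eigenvalues *bulk*.

By Proposition 8 and (10), except with probability $CN^{1-D}$,
$$\Lambda^{(T)}(z)\le b\theta\qquad\text{for all }z\in\mathcal Z\text{ and }|T|\le\log N.$$
Whenever $\Lambda^{(T)}(z)\le b\theta$, the matrix $\operatorname{Im}G^{(T)}(z)$ satisfies the hypotheses of both parts of Lemma 7.

**Step 1: the sup-norm.** Fix $T$ with $|T|\le\frac\gamma2\log N$. On $\mathcal D$, each vertex has at least $\gamma d/2$ neighbours outside $T$. By Lemma 7(b), (11) and a union bound, there is a constant $K'$ such that
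$$\mathbb P\Big(\mathcal D,\ \max_{z\in\mathcal Z}\max_i|G^{(T)}_{ii}(z)|>K'\Big)\le CN^{2-D}.\tag{15}$$
If $Hv=\lambda v$ and $|z-\lambda|\le2\eta$, then $v(i)^2\le4M\operatorname{Im}G_{ii}(z)$. So the case $T=\emptyset$ gives, with the required probability,
$$\|v\|_\infty^2\le4K'M\qquad\text{for all bulk }v.\tag{16}$$

**Step 2: many nearly equal entries cannot all be large.** Let $r_0\ge2$ be a large constant integer. Fix $T$ with $r_0\le r=|T|\le\frac\gamma2\log N$. For $z\in\mathcal Z$ write $Y=\operatorname{Im}G^{(T)}(z)$. On $\mathcal D$, except with probability $CN^{2-D}$, we have for all $z\in\mathcal Z$
$$\Big\|Y^{1/2}\sum_{i\in T}h_i\Big\|^2\ge\frac{br}{128},\qquad\max_{i\in T}\|Y^{1/2}h_i\|\le C\sqrt d.\tag{17}$$
The first bound is Lemma 7(a), because the coordinates of $\sigma\sum_{i\in T}h_i$ outside $T$ are independent $\mathrm{Bin}(r,p)$ variables. For the second, use $\|Y^{1/2}h_i\|\le\sigma^{-1}\sum_jA_{ij}\sqrt{Y_{jj}}$, together with (15) and the Chernoff bound $Cd$ for the degrees.

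Suppose a bulk eigenvector satisfies $v(i)\in[t,t+d^{-2}]$ for all $i\in T$, where $t>0$. Let $\lambda$ be its eigenvalue, and choose $z\in\mathcal Z$ with $|z-\lambda|\le2\eta$. Outside $T$, the eigenvalue equation reads
$$(H^{(T)}-\lambda)\,v|_{T^c}=-\sum_{i\in T}v(i)\,h_i|_{T^c}.$$
Since $Y=\eta(G^{(T)})^*G^{(T)}$ and $\|G^{(T)}(H^{(T)}-\lambda)\|\le3$, we get
$$\Big\|Y^{1/2}\sum_{i\in T}v(i)h_i\Big\|\le3\sqrt M .$$
Together with (17), this gives $t\sqrt{br/128}\le3\sqrt M+Crd^{-3/2}$. As $r\le d$, we conclude that $rt^2\le C_2\log N$.

Call $T$ *exceptional* if there are a bulk $v$ and $t>0$ with $|T|\,t^2>C_2\log N$ and $v(i)\in[t,t+d^{-2}]$ for all $i\in T$. We have proved
$$\mathbb P(\mathcal D,\ T\text{ is exceptional})\le CN^{2-D}.$$

**Step 3: counting.** Apply Markov's inequality and a union bound over $r$. With probability at least $1-CN^{-\varepsilon'}$, (16) holds and, for every $r\in[r_0,\frac\gamma2\log N]$, at most a fraction $1/N$ of the $r$-element sets is exceptional. Work on this event.

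Let $t_0$ be a large constant. Suppose a bulk $v$ has exactly $k\ge1$ entries in $[t,t+d^{-2}]$, where $t\ge t_0$. Put
$$r=r_0+\lfloor C_2t^{-2}\log N\rfloor .$$
Then $r\le\frac\gamma2\log N$, and (16) gives $r\le Ct^{-2}\log N$. Every $r$-element subset of these $k$ positions is exceptional. So either $k<2r$, or
$$\Big(\frac k{2N}\Big)^r\le\binom kr\Big/\binom Nr\le\frac1N .$$
In both cases $k/N\le2N^{-1/r}\le2e^{-c't^2}$.

Sum over $t=t_0+jd^{-2}$, $j\ge0$, for both $v$ and $-v$. With $c=c'/2$ this gives $N^{-1}\sum_ie^{cv(i)^2}\le Cd^2$. ∎

## 5. Proofs of the remaining statements

### 5.1 From empirical laws to projections

**Lemma 9.** Let $V=(x_1,\dots,x_n)$ be a random $N\times n$ matrix with exchangeable rows. It can be coupled with a standard Gaussian matrix $Z=(Z_1,\dots,Z_n)$ so that each difference $y=x_a-Z_a$ satisfies
$$\mathbb E\,y(1)^2\le2\,\mathbb E\Delta(V)^2+CN^{-c},\qquad\|\langle q,y\rangle\|_{L^s}\le C_s\|y(1)\|_{L^s}$$
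for all $s\ge2$ and all unit vectors $q\perp\mathbf 1$.

*Proof.* Start with $Z$ independent of $V$. The Wasserstein distance between two empirical laws on $N$ points is attained by a matching. So we can reorder the rows of $Z$ to obtain $\|V-Z\|_F\le\sqrt N(\Delta(V)+\Delta(Z))$. Then apply one independent uniform permutation to the rows of both matrices. Both now have their original laws, and the rows of the pair are exchangeable. This gives the first bound.

For the second, let $\pi$ be a uniform involution with $\lfloor N/2\rfloor$ transpositions. For $q\perp\mathbf 1$, the vector $\mathbb E_\pi\,\pi q$ equals $-q/(N-1)$ if $N$ is even, and $0$ if $N$ is odd. By convexity it is therefore enough to bound, for each fixed $\pi$,
$$\langle q-\pi q,y\rangle=\sum_{(ij)\in\pi}(q_i-q_j)(y(i)-y(j)).$$
By exchangeability, inserting independent random signs in this sum does not change its law. The inequalities of Khintchine and Minkowski give the claim. ∎

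The rows of $V=(v_{k_1},\dots,v_{k_n})$ are exchangeable in both graph models, so the lemma applies to it.

### 5.2 Theorem 1(b) and (c)

On the event of part (a), every bulk eigenvector has $\tau(v)\le Cd^2e^{-cL^2/2}\le1/L$. Proposition 4 with $\epsilon=1/L$ gives (b).

For (c), recall that the expected spectral distribution of $H$ converges to the semicircle law when $d\to\infty$. By interlacing and the bounded differences inequality, there is $\kappa'>0$ such that $\max_a|\lambda_{k_a}|\le2-\kappa'$ with probability at least $1-Ce^{-cN}$. So (b) gives $\mathbb E\Delta(V)^2\le Cd^{-c}$. In the coupling of Lemma 9 we thus have $\|y(1)\|_{L^2}\le Cd^{-c}$.

Put $s'=s+\varepsilon$. Since $d\ge(s'/2+\varepsilon/2)\log N$, part (a) holds with failure probability at most $CN^{1-s'/2}$. On its event, bulk eigenvectors satisfy
$$\frac1N\sum_i|v(i)|^{s'}\le C(\log d)^{s'/2}.$$
The left side never exceeds $N^{s'/2-1}$. By exchangeability, $\|y(1)\|_{L^{s'}}\le C\sqrt{\log d}$. Interpolation between $L^2$ and $L^{s'}$ gives $\|y(1)\|_{L^s}\le Cd^{-c}$, and Lemma 9 gives (2). ∎

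### 5.3 Theorem 2

Take $\eta=L/N$. By Proposition 8, $\mathbb E\Lambda(E+\mathrm i\eta)\to0$ for each $E\in(-2,2)$.

Fix any orthogonal eigenbasis and a vertex $i$. Put $a_k=v_k(i)^2/N$, so that
$$\sum_ka_k=1,\qquad\operatorname{Im}G_{ii}=\sum_k\frac{a_k\eta}{(\lambda_k-E)^2+\eta^2}.$$
Let $t_i$ be the sum of those $a_k$ that exceed $L\eta$. Then $\sum_it_i=\sum_k\tau(v_k)$. For $a>L\eta$ we have
$$\int_{\mathbb R}\min(1,a\eta/x^2)\,dx=4\sqrt{a\eta}\le4aL^{-1/2}.$$
Treating the large and small weights separately, we obtain
$$\int_{\mathbb R}\min(\operatorname{Im}G_{ii},1)\,dE\le\pi(1-t_i)+4L^{-1/2}.$$

On the other hand, $\min(\operatorname{Im}G_{ii},1)\ge\operatorname{Im}m-\min(|G_{ii}-m|,1)$. Averaging over $i$ gives
$$\frac1N\sum_k\tau(v_k)\le1+2L^{-1/2}-\frac1\pi\int_{-2}^2(\operatorname{Im}m-\Lambda)(E+\mathrm i\eta)\,dE .$$
Let $U$ be the right side plus the fraction of eigenvalues outside $[-3,3]$. It is nonnegative and does not depend on the basis. By dominated convergence and the semicircle law, $\mathbb EU\to0$.

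Put $\epsilon=\max(1/L,(\mathbb EU)^{1/3})$. Call $k$ *good* if $\tau(v_k)\le\epsilon$ and $|\lambda_k|\le3$. In every eigenbasis, at most $NU/\epsilon$ indices are not good. With probability at least $1-\epsilon$, this number is at most $\epsilon N$. Proposition 4 now proves (a).

Also $\sum_k\mathbb P(k\text{ is not good})\le\epsilon^2N$. So all but $\epsilon N$ deterministic indices are good with probability at least $1-\epsilon$. For any $n$ such indices, Proposition 4 gives $\mathbb E\Delta(V)^2\le C\epsilon^c$. Lemma 9 proves (b). ∎

### 5.4 Theorem 3

We use two known delocalization bounds for regular graphs. Each holds for all eigenvectors with probability $1-O(N^{-D})$, for any fixed $D$.

* If $(\log N)^4\ll d\le N^{1/2}$, then $\|v\|_\infty\le C(\log N)^2$ [BKY, Corollary 1.2].
* If $N^{1/2}\le d\le N/2$, then $\|v\|_\infty\le CN^\delta$ for any fixed $\delta>0$ [He, Corollary 1.4].

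So for any fixed $a>0$ and $C_0>2/a$, we have $\|v\|_\infty\le d^a$ with this probability throughout the range $(\log N)^{C_0}\le d\le N/2$.

With $a=1/30$ and $C_0=61$, this gives $\tau(v)=0$ for all eigenvectors. By the norm bound in Section 2, all nontrivial eigenvalues of $H$ are $O(1)$ with probability at least $1-1/N$. Proposition 4 with $\epsilon=1/L$ gives the bound on $\Delta$, and Lemma 9 gives (2) for $s=2$.

For $s>2$, the same coupling satisfies $\|y(1)\|_{L^2}\le Cd^{-c}$ and $\|y(1)\|_{L^{2s}}\le Cd^a$, where $c$ does not depend on $a$. Choose $a$ small in terms of $n$ and $s$, interpolate, and apply Lemma 9. ∎
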